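\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Stability of the uniqueness regime for particle systems without attractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
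Crawford and De Roeck proved that exponential ergodicity of an attractive spin system survives small perturbations of the rates. We treat systems that are not attractive. In dimensions one and two, every translation invariant, finite-range, rapidly mixing particle system is stable in this sense. In higher dimensions the same holds if the single-spin rates are positive and the stationary measure is a finite-range Gibbs measure, in particular for reversible systems with positive rates. For the latter we also show that rapid mixing is equivalent to a logarithmic Sobolev inequality in infinite volume. As an application, the Ising measure satisfies this inequality in the whole uniqueness phase except the critical point, and \emph{every} translation invariant finite-range dynamics with positive flip rates that preserves it is stable.
\end{abstract}

\section{Introduction}

Suppose that an interacting particle system on $\Z^d$ converges exponentially fast to a unique stationary measure, and change all of its rates by a small amount. Does the new system still have only one stationary measure? The change acts everywhere and at all times, and it usually destroys reversibility, so the theory of Gibbs measures does not answer the question.

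Crawford and De Roeck \cite{CD} showed that the answer is yes when the unperturbed system is \emph{attractive}. They deduced that ferromagnetic Ising Glauber dynamics is stable throughout the uniqueness phase, away from the critical point. They left open whether attractivity is necessary, and pointed out that their method says nothing about non-attractive dynamics for the same Ising measure.

Here we dispense with attractivity. Call a system \emph{rapidly mixing} if, from any initial state, its law in a box of side $n$ is within $Cn^pe^{-ct}$ of stationarity at time $t$. For attractive systems this follows from the hypothesis of \cite{CD}.

\begin{theorem}[Stability of uniqueness]\label{T:intro}
Consider a translation invariant finite-range particle system on $\Z^d$. In each of the following cases, all sufficiently small finite-range perturbations have a unique stationary measure and converge to it exponentially fast.
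\begin{enumerate}
\item The system is rapidly mixing and $d\le2$.
\item The system is rapidly mixing, its single-spin rates are positive, and its stationary measure is a finite-range Gibbs measure.
\item The single-spin rates are positive, and the system preserves the Gibbs measure of a finite-range ferromagnetic Ising model with $h\ne0$ or $\beta<\beta_c$.
\end{enumerate}
\end{theorem}

The precise statements are Theorem \ref{T:main} and Corollary \ref{C:Ising}. Neither dynamics has to be reversible, several spins may jump at once, and the perturbation need not be translation invariant. Case 3 contains the main theorem of \cite{CD} for translation invariant couplings. Its range of parameters is optimal, since at the critical point an arbitrarily small increase of $\beta$ produces two stationary measures.

One would like case 1 to hold in every dimension. We do not prove this. For $d\ge3$ and a stationary measure that is not Gibbs, we need positive rates together with the stronger mixing condition \eqref{F} below.

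\subsection{Previous results}

Holley \cite{Ho} treated attractive perturbations of attractive systems, and \cite{CD} allowed arbitrary perturbations. Without attractivity, one can perturb in the high noise regime \cite{L}, or more generally under the finite space-time criteria of Maes and Shlosman \cite{MS}. Our proof also passes through a finite space-time criterion. The work lies in deriving one from mixing of the infinite system alone.

Cubitt, Lucia, Michalakis and P\'erez-Garc\'{\i}a \cite{CLMP} showed that under rapid mixing a small perturbation changes local expectations only slightly. This does not exclude several stationary measures close to each other. For quantum systems, rapid mixing can be destroyed by weak perturbations \cite{MRSCT}. Marcovici and Taati \cite{MT} proved that positive-rate systems with a stationary Bernoulli measure mix rapidly; by case 2 these systems are stable.

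Logarithmic Sobolev inequalities that are uniform in the volume and the boundary condition are equivalent to strong spatial mixing \cite{SZ}. For the Ising model, log-Sobolev inequalities are known for $\beta<\beta_c$ \cite{BD,DSS}, and for the planar nearest neighbor model with $h\neq0$ \cite{SS}. For $d\geq3$, strong mixing is expected to fail in part of the uniqueness phase, even on cubes. Recently Yin and Khemani \cite{YK} obtained a spectral gap on tori without strong mixing or monotonicity, for Glauber dynamics of Gibbs measures joined to a product measure by a path with decay of correlations. They do not treat non-reversible perturbations. For case 3 we prove that the \emph{infinite-volume} log-Sobolev inequality needs no strong mixing.

\begin{theorem}\label{T:IsingLSI}
The Gibbs measure of a translation invariant finite-range ferromagnetic Ising model on $\Z^d$ satisfies a logarithmic Sobolev inequality whenever $h\neq0$ or $\beta<\beta_c$.
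\end{theorem}

For an attractive system, mixing forces copies driven by the same noise to coalesce, and this is what \cite{CD} exploits. In general, the initial condition may survive in nonlocal observables that a perturbation could uncover. We replace coalescence by an area law: the information that survives about a box is at most of the order of its boundary. Comparing a volume term with a boundary term is the idea of the entropy method \cite{HS,MT}, and our use of the chain rule is related to Montanari's pinning argument \cite{Mo}. The perturbation arrivals below are taken from \cite{CD}, and the recursion for oscillations is of Dobrushin's type.

\section{A General Theorem For Non-Attractive Particle Systems}

\subsection{Setup and Result}

Let $S$ be a finite set with a marked element $o$, and let $\Omega=S^{\Z^d}$. We write $|x|$ for the $\ell^\infty$ norm, $B_n(x)=\{y:|y-x|\le n\}$ and $B_n=B_n(0)$. The configuration $\sigma^D$ is obtained from $\sigma$ by setting all spins in $D$ to $o$. For $f\in C(\Omega)$ put
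\[
\osc f=\sup f-\inf f,\qquad \delta_xf=\sup\{|f(\sigma)-f(\sigma')|:\ \sigma=\sigma'\text{ off }x\},
\]
so that $\osc f\le\sum_x\delta_xf$. The total variation distance is $\|\nu-\nu'\|=\sup_A|\nu(A)-\nu'(A)|$, and $\|\nu-\nu'\|_V$ is the distance between the marginals on $V$.

A \emph{dynamics of range $r\geq 1$} is a generator
\[
L=\sum_xL_x,\qquad L_xf(\sigma)=\sum_{\sigma'}c_x(\sigma,\sigma')\big(f(\sigma')-f(\sigma)\big).
\]
The last sum runs over those $\sigma'$ that agree with $\sigma$ off $B_r(x)$ and whose lexicographically first disagreement with $\sigma$ is at $x$. The rates $c_x\ge0$ are uniformly bounded and depend only on spins in $B_r(x)$. Every finite-range system with bounded rates has this form for $r$ large; see \cite{L} for the construction of the semigroup. We compare dynamics $L^0,L^1$ of range $r$, with semigroups $P_t$ and $P^1_t$, and set
\[
\epsilon=\sup_{x,\sigma,\sigma'}|c^0_x(\sigma,\sigma')-c^1_x(\sigma,\sigma')|.
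\]
The constants $C,c>0$ depend only on $L^0$ and $r$, and may change from line to line.

\begin{assumption}[Rapid mixing]\label{A}
The rates $c^0$ are translation invariant, and for some probability measure $\mu$ and some $p<\infty$,
\begin{equation}\label{M}
\theta(n,t):=\sup_\sigma\|P_t(\sigma,\cdot)-\mu\|_{B_n}\le Cn^pe^{-ct},\qquad n\ge1,\ t\ge0.
\end{equation}
\end{assumption}

Then $\mu$ is the only stationary measure of $L^0$, and it is translation invariant. In dimension $d\ge3$ we use three more notions.
\begin{itemize}
\item $L^0$ is \emph{noisy} if $c^0_x(\sigma,\sigma^{\{x\}})>0$ whenever $\sigma(x)\ne o$. This is weaker than positivity of all single-spin rates.
\item $\mu$ is \emph{Gibbs} if it is a Gibbs measure for a real-valued, translation invariant, finite-range potential. We take $r$ larger than the range of the potential. If $L^0$ is reversible with positive single-spin rates, then $\mu$ is Gibbs, because detailed balance makes its single-site conditional probabilities positive and local.
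\item A dynamics \emph{forgets single spins} if its semigroup satisfies
\begin{equation}\label{F}
\delta_xP_tf\le Ce^{-ct}\osc f\qquad\text{for all }x\in\Z^d,\ t\geq0,\ f\in C(\Omega).
\end{equation}
This implies \eqref{M}, as we check after Lemma \ref{L:chain}.
\end{itemize}

\begin{theorem}\label{T:main}
Let $L^0$ satisfy Assumption \ref{A}. There is $\epsilon_0=\epsilon_0(L^0,r)>0$ such that the following holds whenever $\epsilon\le\epsilon_0$.
\begin{enumerate}
\item If $d\le2$, then $L^1$ has a unique stationary measure $\mu^1$, and for all cylinder functions $f$,
\[
\|P^1_tf-\mu^1(f)\|_\infty\le C(f)e^{-ct},
\]
where $C(f)$ is invariant under translations of $f$.
\item Let $d$ be arbitrary and $L^0$ noisy. Suppose that $\mu$ is Gibbs, or that $L^0$ forgets single spins. Then $L^1$ forgets single spins. In particular it satisfies \eqref{M} and the conclusion of part 1.
\end{enumerate}
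\end{theorem}

\subsubsection{Main application: general Ising dynamics}

Take $S=\{-1,1\}$ and the Hamiltonian $-\sum J_{xy}\sigma(x)\sigma(y)-h\sum\sigma(x)$, where $J\ge0$ is translation invariant and of finite range. Let $h\ne0$ or $\beta<\beta_c$, and let $\mu$ be the Gibbs measure. We quote two facts.
\begin{enumerate}
\item Weak spatial mixing holds: $\langle\sigma(0)\rangle^+_{B_n}-\langle\sigma(0)\rangle^-_{B_n}\le Ce^{-cn}$. See \cite{Hi,O} for $h=0$, $\beta<\beta_c$, and \cite{CD,O} for $h\ne0$.
\item Under weak spatial mixing, the expectations of $\sigma_t(0)$ for the heat-bath dynamics started from all $+$ and from all $-$ differ by at most $Ce^{-ct}$ \cite{MO}.
\end{enumerate}
The monotone coupling and a union bound then give \eqref{M} for the heat-bath dynamics, with $p=d$. Theorem \ref{T:LSI} below turns this into Theorem \ref{T:IsingLSI}, and into rapid mixing for every other noisy translation invariant dynamics preserving $\mu$. Theorem \ref{T:main} now yields the following.

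\begin{corollary}\label{C:Ising}
Let $h\neq0$ or $\beta<\beta_c$. Every noisy, translation invariant, finite-range dynamics that leaves $\mu$ invariant satisfies Assumption \ref{A} and the conclusion of Theorem \ref{T:main}(2).
\end{corollary}

The non-attractive example in \cite{CD} flips neighboring pairs, $++\leftrightarrow--$. On their own these moves conserve the staggered magnetization, so they also preserve the Gibbs measures with a staggered field. Some hypothesis such as noise is therefore needed in the corollary. It applies as soon as reversible single flips are added, however slow they are.

\subsection{Coupling construction}

Each site carries an independent Poisson process of rate $\lambda$, and each arrival $(x,t)$ carries an independent uniform variable $U\in[0,1]$. We fix $\lambda$ large enough for all $L^1$ with $\epsilon\le1$. Given the spins in $B_r(x)$, divide $[0,1]$, in a fixed order, into intervals of lengths $c^i_x(\sigma,\sigma')/\lambda$ and a remainder. The arrival performs the jump whose interval contains $U$, and does nothing on the remainder. This defines update maps $g^i_x(\cdot,U)$ that read and write only in $B_r(x)$.

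If $L^0$ is noisy, choose $\kappa>0$ so that its single-spin jumps to $o$ have rate at least $2\kappa$, and assume $\epsilon\le\kappa$. We then subtract $\kappa$ from these rates in both dynamics, and reserve the initial interval $[0,\kappa/\lambda]$ for \emph{resets} $\sigma\mapsto\sigma^{\{x\}}$.

An arrival is a \emph{perturbation arrival} if $g^0_x(\cdot,U)\ne g^1_x(\cdot,U)$. The endpoints of the intervals move by at most $C\epsilon$, so this has probability at most $C\epsilon$. We write $X^\sigma_t$ for the unperturbed process started from $\sigma$, and $\xi_V$ for the arrivals in $V\times[0,t]$ together with their $U$'s.

A \emph{chain} is a sequence of arrivals at increasing times in $[0,t]$ whose consecutive sites are at distance at most $2r$. Write $y\leadsto z$ if $y=z$, or if some chain starts in $B_r(y)$ and ends in $B_r(z)$.

\begin{lemma}\label{L:chain}
There is a constant $v\ge1$ for which the following holds.
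\begin{enumerate}
\item For each $y$, the probability that $y\leadsto z$ for some $z$ with $|z-y|\ge n$ is at most $e^{vt-n}$. The same holds with $z\leadsto y$.
\item Let two evolutions have the same initial spins, arrivals and update maps outside $V$. If they differ at $z$ at time $t$, then $y\leadsto z$ for some $y$ with $\dist(y,V)\le r$, using only arrivals outside $V$. If only their initial spins in $V$ differ, then $y\leadsto z$ for some $y\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The event in part 1 requires a chain of $m=\lceil n/2r\rceil$ arrivals. The expected number of these is at most $b^m/m!\le\exp(e^{2r}b-2rm)$, where $b=(4r+1)^d\lambda t$. For part 2, follow the disagreement backwards in time. A common arrival at $x$ can produce a disagreement only if there already is one in $B_r(x)$.
\end{proof}

In particular, for both semigroups,
\begin{equation}\label{cone}
\delta_xP_tf\le\sum_ye^{vt-|x-y|}\delta_yf .
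\end{equation}
If $f$ depends only on $B_n$, we may bound $\delta_xP_tf$ by \eqref{F} for $|x|\le n+2vt$ and by \eqref{cone} otherwise. Summing over $x$ shows that \eqref{F} implies \eqref{M}.

\subsection{Erasing a discrepancy}

Consider an observer who sees the arrivals outside a finite set $\Lambda$, and the spins at time $t$ outside a hidden set $H$. Define
\[
Z^H_{\Lambda,t}(\sigma)=\big(X^\sigma_t|_{H^c},\,\xi_{\Lambda^c}\big),\qquad
\rho^H_{\Lambda,t}(\sigma,\sigma')=\big\|\Law Z^H_{\Lambda,t}(\sigma)-\Law Z^H_{\Lambda,t}(\sigma')\big\| .
\]
We omit $H$ when it is empty. The function $\rho$ satisfies the triangle inequality, and conditioning on all arrivals up to time $s$ gives
\begin{equation}\label{compose}
\rho^H_{\Lambda,s+t}(\sigma,\sigma')\le\E\,\rho^H_{\Lambda,t}(X^\sigma_s,X^{\sigma'}_s).
\end{equation}
Because $\xi_{\Lambda^c}$ is revealed, $\rho$ is insensitive to whatever happens far from $\Lambda$.

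\begin{lemma}[Locality]\label{L:local}
Let $R\ge r$ and $\Lambda\subset B_R$. Define $\tilde\rho$ like $\rho$, but with the update maps $g^1$ in $B_{5R}$ and arbitrary update maps of range $r$ elsewhere. Suppose that $\tau=\tau'$ off $B_R$, and that $\tau=\sigma$ and $\tau'=\sigma'$ on $B_{5R}$. Then
\[
\tilde\rho^H_{\Lambda,t}(\tau,\tau')\le\rho^H_{\Lambda,t}(\sigma,\sigma')+CR^d\big(e^{vt-R}+\epsilon t\big).
\]
\end{lemma}

\begin{proof}
Extend an optimal coupling of the two observations to a coupling $(\xi,\xi')$ of two full families of arrivals. With probability $1-\rho^H_{\Lambda,t}(\sigma,\sigma')$ we have $\xi=\xi'$ off $\Lambda$ and $X^\sigma_t(\xi)=X^{\sigma'}_t(\xi')$ off $H$. Discard the event that either family has a perturbation arrival in $B_{5R}$, or has $y\leadsto z$ with $|y-z|\ge R$ and one of $y,z$ in $B_{3R}$. This costs the stated error.

Let $\tilde X$ be the modified evolution. By Lemma \ref{L:chain}(2) with $V=B_{5R}^c$, we have $\tilde X^\tau_t(\xi)=X^\sigma_t(\xi)$ and $\tilde X^{\tau'}_t(\xi')=X^{\sigma'}_t(\xi')$ on $B_{3R}$. By the same lemma with $V=B_R$, we have $\tilde X^\tau_t(\xi)=\tilde X^{\tau'}_t(\xi')$ off $B_{3R}$. So the two modified observations agree.
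\end{proof}

The next lemma is the core of the proof. It says that a single discrepancy can be erased, or else moved into a set $H$ lying far away on one side.

\begin{lemma}[Erasure]\label{L:erase}
Under the hypotheses of either part of Theorem \ref{T:main}, there are arbitrarily large $T$ with the following property. For some $R\ge T^2$, some $\Lambda\subset B_R$, a finite set $H$ and a Euclidean unit vector $\bu$,
\[
\rho^H_{\Lambda,T}(\sigma,\sigma')\le T^{-d-1}\quad\text{whenever }\sigma=\sigma'\text{ off }0,\qquad\text{and}\qquad\sum_{y\in H}e^{-\bu\cdot y/T}\le\frac1T .
\]
Under the hypotheses of part 2 one can take $H=\emptyset$.
\end{lemma}

The next three subsections prove this lemma. We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $T$ large and then $\epsilon$ small. By Lemmas \ref{L:local} and \ref{L:erase}, translated to $x$,
\[
\|P^1_T(\sigma,\cdot)-P^1_T(\sigma',\cdot)\|_{(x+H)^c}\le2T^{-d-1}\qquad\text{if }\sigma=\sigma'\text{ off }x .
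\]
Put $D=x+H$ and $B=B_{2vT}(x)$, and split
\[
f(\sigma)=\big[f(\sigma)-f(\sigma^D)\big]+\big[f(\sigma^D)-f(\sigma^{D\cup B})\big]+f(\sigma^{D\cup B}).
\]
The first term has oscillation at most $2\sum_{y\in D}\delta_yf$. The second has oscillation at most $2\sum_{y\in B}\delta_yf$ and does not depend on the spins in $D$. The third does not depend on the spins in $B$, and we apply \eqref{cone} to it. This gives
\begin{equation}\label{rec}
\delta_xP^1_Tf\le\sum_zk(z)\,\delta_{x+z}f,\qquad
k(z)=2\cdot\mathbf 1_H(z)+4T^{-d-1}\mathbf 1_{|z|\le2vT}+e^{vT-|z|}\mathbf 1_{|z|>2vT}.
\end{equation}

\emph{Part 1.} We have $\sum_zk(z)e^{-\bu\cdot z/T}\le C/T$, and we choose $T$ so that this is at most $e^{-2v\sqrt d-1}$. Iterating \eqref{rec},
\[
\delta_xP^1_{jT}f\le e^{-(2v\sqrt d+1)j}\sum_ye^{\sqrt d\,|x-y|/T}\delta_yf .
\]
Let $f$ depend only on $B_n(x_0)$. Use this bound for $|x-x_0|\le n+2vjT$, and \eqref{cone} for the other $x$. Summing gives $\osc P^1_{jT}f\le C_ne^{-j/2}\osc f$, with $C_n$ independent of $x_0$. Since $\osc P_t^1f$ is nonincreasing in $t$ and a stationary measure exists, part 1 follows.

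\emph{Part 2.} Now $H=\emptyset$, so $\sum_zk(z)e^{|z|/T}\le e^{-1}$ for $T$ large. Hence $\sup_x\delta_xP^1_{jT}f\le e^{-j}\osc f$. Applying this to $P^1_sf$ with $0\le s<T$ gives \eqref{F}.
\end{proof}

Section \ref{S:LSI} uses a finite-volume version of part 2. Let $P^V_t$ be generated by $\sum_{x\in V}L^0_x$. Lemma \ref{L:local} allows arbitrary maps outside $B_{5R}$, so \eqref{rec} holds for $P^V_T$ at every $x$ with $\dist(x,V^c)>5R$. Induction on $j$ gives
\[
\delta_xP^V_{jT}f\le\big(e^{-j}+e^{-(\dist(x,V^c)-5R)/T}\big)\osc f
\]
for all $x$, the bound being trivial at the remaining sites. Thus, under the hypotheses of part 2,
\begin{equation}\label{FV}
\delta_xP^V_tf\le C\big(e^{-ct}+e^{-c\dist(x,V^c)}\big)\osc f .
\end{equation}

\begin{remark}
For an attractive spin system satisfying the hypothesis of \cite{CD}, the monotone construction gives $\P(X^\sigma_T\neq X^{\sigma'}_T)\le CT^de^{-cT}$ when $\sigma,\sigma'$ differ at one site. Lemma \ref{L:erase} then holds at every site with $H=\emptyset$, without noise or translation invariance. So the argument above also recovers the general theorem of \cite{CD}.
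\end{remark}

\subsection{An area law}

We write $I$ for mutual information and $\mathsf H$ for Shannon entropy.

\begin{lemma}\label{L:area}
Let $\Lambda=B_R$, $2\le t\le R$ and $\theta(R,t-1)\le1/R$. Start the unperturbed process from a random $X_0$ that is independent of the arrivals and deterministic outside $\Lambda$. Let $W$ be a finite-valued function of $X_0$ and of the arrivals in $\Lambda\times[0,1]$. Then
\[
I\big(W;(X_t,\xi_{\Lambda^c})\big)\le CtR^{d-1}.
\]
\end{lemma}

\begin{proof}
Define a configuration $Y$ as follows. On $\Lambda$, it is the state at time $t$ obtained from $X_0$ using only the arrivals in $\Lambda$. On $\Lambda^c$, it is the state obtained from $(X_0)^\Lambda$ using only the arrivals in $\Lambda^c$. By Lemma \ref{L:chain},
\[
p_z:=\P\big(Y(z)\ne X_t(z)\big)\le\min\big(1,e^{vt+r-||z|-R|}\big).
\]
By Fano's inequality, $\mathsf H(X_t(z)\mid Y(z))$ and $\mathsf H(Y(z)\mid X_t(z))$ are both at most $C\sqrt{p_z}$. Moreover $\sum_z\sqrt{p_z}\le CtR^{d-1}$. The restriction $Y|_{\Lambda^c}$ is a function of $\xi_{\Lambda^c}$, which is independent of $(W,Y|_\Lambda)$. Replacing $X_t$ by $Y$, and then changing back inside $\Lambda$, we get
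\[
I\big(W;(X_t,\xi_{\Lambda^c})\big)\le I(W;Y|_\Lambda)+CtR^{d-1}\le I(W;X_t|_\Lambda)+2CtR^{d-1}.
\]
By the Markov property at time $1$, the conditional law of $X_t|_\Lambda$ given $W$ is within $1/R$ of $\mu|_\Lambda$. So there is a variable $Y'$, independent of $W$, with $\P(Y'\ne X_t|_\Lambda)\le1/R$. Fano's inequality gives
\[
I(W;X_t|_\Lambda)\le\mathsf H\big(X_t|_\Lambda\bigm|Y'\big)\le\log2+R^{-1}|\Lambda|\log|S|. \qedhere
\]
\end{proof}

In the next two subsections $t$ is a large integer, and
\[
n=t^2,\qquad R=\lceil e^{at}\rceil .
\]
By \eqref{M} we can fix $a>0$ so small that $\theta(10R,t-1)\le1/R$ for large $t$. A quantity is \emph{negligible} if it is $O(t^{-K})$ for every $K$, uniformly in the configurations involved. The radius called $R$ in Lemma \ref{L:erase} will be $2R$.

\subsection{Convex position: Proof of Lemma \ref{L:erase} for $d\le2$}

Let $w=t^3$. There are points $x_1,\dots,x_M\in B_{R/2}$ and unit vectors $\bu_1,\dots,\bu_M$ such that
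\begin{equation}\label{convex}
\bu_j\cdot(x_i-x_j)\ge w\quad\text{for all }i>j,\qquad M\ge c(R/w)^{(d+1)/2}.
\end{equation}
For $d=1$ take $x_j=jw$. For $d=2$ let $q=\lfloor\sqrt{R/(12w)}\rfloor$ and take the $q^3$ points
\[
3w\,(\alpha q,\ \alpha^2+\gamma),\qquad \alpha\in\{1,\dots,q\},\quad\gamma\in\{1,\dots,q^2\},
\]
listed so that $\gamma$ is nondecreasing. From the point $(\alpha,\gamma)$ to a later point $(\alpha',\gamma')$, the scalar product with $(-2\alpha/q,1)$ increases by $3w[(\alpha'-\alpha)^2+\gamma'-\gamma]\ge3w$. This vector has length at most $\sqrt5$, which proves \eqref{convex}. The restriction $d\le2$ enters here: we need $M$ to be much larger than $tR^{d-1}$.

Let $\Lambda=B_R$. For large $t$ the blocks $b_j=B_n(x_j)$ are disjoint and contained in $\Lambda$. Put $V_j=\bigcup_{i\ge j}b_i$, with $V_{M+1}=\emptyset$. Write $\eta^\circ$ for $\eta$ with all spins outside $B_{5R}$ set to $o$. Start the process from $X_0=\eta^\circ$ with $\eta\sim\mu$, and let $Z=(X_t,\xi_{\Lambda^c})$. By the chain rule and Lemma \ref{L:area},
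\[
\sum_{j=1}^MI\big(X_0|_{b_j};Z\bigm|X_0|_{V_j^c}\big)=I\big(X_0|_{V_1};Z\bigm|X_0|_{V_1^c}\big)\le CtR^{d-1}.
\]
So some term is at most $Ctw^{3/2}R^{-1/2}$, which is negligible. Fix such an index $j$, and put $H=\bigcup_{i>j}B_{2n}(x_i)\subset B_R$.

Let $Q(\eta)$ be the conditional law of $(X_t|_{H^c},\xi_{\Lambda^c})$ given that $X_0=\eta^\circ$ off $V_{j+1}$. Let $\bar Q(\eta)$ be its conditional law given that $X_0=\eta^\circ$ off $V_j$. Where a condition has probability zero, we use some fixed law. By Pinsker's inequality, $\|Q-\bar Q\|$ has negligible $\mu$-mean.

For $\mu$-almost every $\eta$, the law $Q(\eta)$ is a mixture of laws of $Z^H_{\Lambda,t}(\tau)$ with $\tau=\eta^\circ$ off $V_{j+1}$. By Lemma \ref{L:chain}, each of these is within $|B_R|e^{vt-n}$ of the law of $Z^H_{\Lambda,t}(\eta^\circ)$. Therefore
\[
\Delta(\eta):=\big\|\Law Z^H_{\Lambda,t}(\eta^\circ)-\bar Q(\eta)\big\|
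\]
has negligible $\mu$-mean. It takes values in $[0,1]$ and depends only on the spins in $B_{5R}$. Hence $\E\Delta(X^\sigma_t)\le\mu(\Delta)+\theta(5R,t)$ is negligible for \emph{every} $\sigma$.

The law $\bar Q(\eta)$ does not depend on the spins in $b_j$. So if $\eta=\eta'$ off $b_j$, the triangle inequality and Lemma \ref{L:local} with $L^1=L^0$ give
\[
\rho^H_{\Lambda,t}(\eta,\eta')\le\Delta(\eta)+\Delta(\eta')+CR^de^{vt-R}.
\]
Now let $\sigma=\sigma'$ off $x_j$. Then $X^\sigma_t=X^{\sigma'}_t$ off $b_j$, except with probability $e^{vt-n}$. By \eqref{compose}, $\rho^H_{\Lambda,2t}(\sigma,\sigma')$ is negligible. With $T=2t$, \eqref{convex} also gives
\[
\sum_{y\in H}e^{-\bu_j\cdot(y-x_j)/T}\le|B_R|\,e^{-(t^3-3t^2)/(2t)},
\]
which is negligible. Translating by $-x_j$ finishes the proof.\qed

\subsection{Interpolation: Proof of Lemma \ref{L:erase} for noisy dynamics}

Here nothing may be hidden from the observer, and we erase the discrepancy by resets. The Gibbs property, or \eqref{F}, is used only in the following lemma. Note that its distance is taken on the whole lattice.

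\begin{lemma}\label{L:heal}
Assume the hypotheses of Theorem \ref{T:main}(2), and let $\mu^D$ be the law of $\eta^D$ for $\eta\sim\mu$. There is $p'<\infty$ such that
\[
\|\mu^DP_s-\mu\|\le C\ell^{p'}e^{-cs}\qquad\text{for all }\ell\geq1,\ D\subset B_\ell,\ s\ge0 .
\]
\end{lemma}

\begin{proof}
Under \eqref{F}, change the spins of $D$ one at a time.

Suppose instead that $\mu$ is Gibbs, with Hamiltonian $\mathcal H$ (including the factor $\beta$). As in \cite{K}, consider the finite-range dynamics $L^*$ with rates
\[
c^*_x(\sigma,\sigma')=c^0_x(\sigma',\sigma)\,e^{\mathcal H(\sigma)-\mathcal H(\sigma')}.
\]
For cylinder functions $f,g$, a change of variables gives $\mu(gL^0_xf)-\mu(fL^*_xg)=\mu(L^0_x(fg))$. The right side sums to zero over $x$, by stationarity. Cylinder functions are a core for both generators, so $\mu(gP_sf)=\mu(fP^*_sg)$.

The density $\psi=d\mu^D/d\mu$ depends only on $B_{\ell+r}$ and is at most $e^{C\ell^d}$. The density of $\mu^DP_s$ is $P^*_s\psi$. Apply Lemma \ref{L:chain} to $L^*$, and take $N=C(\ell^d+s)$ with $C$ large. Then changing the spins outside $B_N$ changes $P_s^*\psi$ by at most $e^{-s}$. Thus $P_s^*\psi$ is within $e^{-s}$ of its conditional expectation given the spins in $B_N$, and
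\[
\|\mu^DP_s-\mu\|\le e^{-s}+\|\mu^DP_s-\mu\|_{B_N}\le e^{-s}+\theta(N,s).\qedhere
\]
\end{proof}

\emph{Step 1: small blocks.} Let $s=\lceil(\log t)^2\rceil$ and $m=\lceil2vs\rceil$. Let $G_x$ be the event that the arrivals in $B_{m+r}(x)\times[0,1]$ consist of exactly one reset at each site of $B_m(x)$. Then $\P(G_x)\ge e^{-Cm^d}=R^{-o(1)}$. Put
\[
\Delta^\Lambda_x(\eta)=\big\|\Law\big(Z_{\Lambda,t}(\eta)\mid G_x\big)-\Law Z_{\Lambda,t}(\eta)\big\| .
\]
If $\eta=\eta'$ off $B_m(x)$, then $X^\eta_t=X^{\eta'}_t$ on $G_x$. Therefore
\begin{equation}\label{small}
\rho_{\Lambda,t}(\eta,\eta')\le\Delta^\Lambda_x(\eta)+\Delta^\Lambda_x(\eta').
\end{equation}

Choose $M\ge c(R/m)^d$ points $x_j\in B_{R/2}$ whose boxes $B_{m+r}(x_j)$ are disjoint. The indicators $W_j$ of the events $G_{x_j}$ are independent. Let $Z=Z_{B_R,t}(\eta)$. By Pinsker's inequality, independence and Lemma \ref{L:area},
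\[
2\,\P(G_0)\sum_j\Delta^{B_R}_{x_j}(\eta)^2\le\sum_jI(W_j;Z)\le I\big((W_j)_j;Z\big)\le CtR^{d-1}.
\]
Averaging over $\eta\sim\mu$, we find an index $j$ with $\mu(\Delta^{B_R}_{x_j})\le R^{-1/3}$, provided $t$ is large. Enlarging $\Lambda$ can only decrease $\Delta^\Lambda_x$. So with $\Lambda=B_{2R}$ from now on, translation invariance gives
\begin{equation}\label{typ}
\mu(\Delta^\Lambda_x)\le R^{-1/3}\qquad\text{for all }x\in B_n .
\end{equation}

\emph{Step 2: a large block in a stationary background.} Resetting all of $B_n$ is too unlikely for Step 1 to apply, so we interpolate. Define
\[
\Psi(\eta)=\rho_{\Lambda,s+t}(\eta,\eta^{B_n}).
\]
Enumerate $B_n$ as $y_1,y_2,\dots$, and let $D_i=\{y_1,\dots,y_i\}$, with $D_0=\emptyset$. For $\eta\sim\mu$, let $Y_i$ be the state at time $s$ started from $\eta^{D_i}$, using the same arrivals for all $i$. Then $Y_{i-1}=Y_i$ off $B_m(y_i)$, except with probability $e^{-vs}$. By Lemma \ref{L:heal}, the law of each $Y_i$ is close to $\mu$. The triangle inequality, \eqref{compose}, \eqref{small} and \eqref{typ} now give
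\[
\mu(\Psi)\le\sum_i\E\,\rho_{\Lambda,t}(Y_{i-1},Y_i)\le|B_n|\big(e^{-vs}+2R^{-1/3}+Cn^{p'}e^{-cs}\big).
\]
This is negligible.

\emph{Step 3: an arbitrary background.} By Lemma \ref{L:local}, with $L^1=L^0$ and radius $2R$, the difference $|\Psi(\eta)-\Psi(\eta')|$ is negligible when $\eta=\eta'$ on $B_{10R}$. Since $\theta(10R,t)\le1/R$, it follows that $\E\Psi(X^\sigma_t)$ is negligible for every $\sigma$.

Let $\sigma=\sigma'$ off $0$. Then $(X^\sigma_t)^{B_n}=(X^{\sigma'}_t)^{B_n}$, except with probability $e^{vt-n}$. With $T=2t+s$, \eqref{compose} and the triangle inequality give
\[
\rho_{\Lambda,T}(\sigma,\sigma')\le e^{vt-n}+\E\Psi(X^\sigma_t)+\E\Psi(X^{\sigma'}_t),
\]
which is negligible. This proves Lemma \ref{L:erase} with $H=\emptyset$.\qed

\section{The logarithmic Sobolev inequality}\label{S:LSI}

Let $\mu$ be a translation invariant Gibbs measure for a finite-range potential as above. For finite $B$, let $E_B$ be the Gibbs kernel that resamples the spins in $B$, and write $E_x=E_{\{x\}}$. Norms refer to $L^q(\mu)$. Set
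\[
\cE(g)=\sum_x\|g-E_xg\|_2^2,\qquad\Ent f=\mu(f\log f)-\mu(f)\log\mu(f).
\]

\begin{theorem}\label{T:LSI}
The following are equivalent.
\begin{itemize}
\item[(a)] Some noisy dynamics that is reversible for $\mu$ satisfies Assumption \ref{A}.
\item[(b)] There is $C$ such that $\Ent(g^2)\le C\cE(g)$ for all cylinder functions $g$.
\item[(c)] Every noisy translation invariant dynamics that preserves $\mu$ satisfies Assumption \ref{A}.
\end{itemize}
\end{theorem}

The new implication is (a)$\Rightarrow$(b). In the next two subsections $L^0$ is a dynamics as in (a). By Theorem \ref{T:main} and its proof, it satisfies \eqref{F} and \eqref{FV}. By detailed balance, each $L^0_x$ is self-adjoint. Let $\cD$ be the space of continuous $g$ with $\sum_x\delta_xg<\infty$. By \eqref{cone} it is preserved by $P_t$.

\subsection{Variances in blocks}

\begin{lemma}\label{L:block}
For $g\in\cD$ and integers $\ell\ge1$,
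\[
\cV_\ell:=\sum_x\|g-E_{B_\ell(x)}g\|_2^2\le C\ell^{d+1}\cE(g).
\]
\end{lemma}

\begin{proof}
Let $\ell\ge r$, $B=B_\ell(x)$, $V=B_{2\ell}(x)$ and $Q=P^V_\ell$. By \eqref{FV}, the operator $(1-E_B)Q$ has norm at most $Ce^{-c\ell}$ on $L^\infty$. Its norm on $L^1$ is at most $2$. By interpolation, its norm on $L^2$ is at most $Ce^{-c\ell}$. It annihilates $E_{B_{3\ell}(x)}g$, so
\[
\|g-E_Bg\|_2\le\|g-Qg\|_2+Ce^{-c\ell}\|g-E_{B_{3\ell}(x)}g\|_2 .
\]
By the spectral theorem, and then by splitting each jump into single-spin changes,
\[
\|g-Qg\|_2^2\le-\ell\sum_{y\in V}\mu(gL^0_yg)\le C\ell\sum_{y\in B_{3\ell}(x)}\|g-E_yg\|_2^2 .
\]
Summing over $x$ gives $\cV_\ell\le C\ell^{d+1}\cE(g)+Ce^{-c\ell}\cV_{3\ell}$.

Since $\cV_\ell\le|B_\ell|(\sum_y\delta_yg)^2$, the number $\Sigma=\sup_{\ell\ge\ell_0}\ell^{-d-1}\cV_\ell$ is finite. For $\ell_0$ large, independently of $g$, we obtain $\Sigma\le C\cE(g)+\Sigma/2$. This proves the claim for $\ell\ge\ell_0$. The remaining cases follow because $\cV_\ell$ increases with $\ell$.
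\end{proof}

Let $f\in\cD$ be strictly positive, and let $\phi(a,b)=a\log(a/b)-a+b$. For finite nonempty $B$,
\begin{align}
\|\sqrt f-E_B\sqrt f\|_2^2&\le\|\sqrt f-\sqrt{E_Bf}\|_2^2\le2\|\sqrt f-E_B\sqrt f\|_2^2,\label{hell}\\
\mu\big(\phi(f,E_Bf)\big)&\le C|B|\,\|\sqrt f-\sqrt{E_Bf}\|_2^2.\label{ent}
\end{align}
The first line holds because $E_B$ is an orthogonal projection and $E_B\sqrt f\le\sqrt{E_Bf}$. The second follows from $f\le e^{C|B|}E_Bf$ and $\phi(a,b)\le C(1+\log_+(a/b))(\sqrt a-\sqrt b)^2$. Lemma \ref{L:block} and \eqref{hell} give
\begin{equation}\label{sumblocks}
\sum_x\big\|\sqrt f-\sqrt{E_{B_j(x)}f}\big\|_2^2\le Cj^{d+1}\cE(\sqrt f),\qquad j\ge1 .
\end{equation}

\subsection{Entropy along the dynamics}

Let $\cR$ be the sites and times of the arrivals, without their $U$'s, and let $P^\cR_t$ be the transition kernel given $\cR$. An arrival at $x$ acts by the kernel $1+L^0_x/\lambda$, which preserves $\mu$. Almost surely, only finitely many arrivals affect a given cylinder function. Hence $P^\cR_t$ preserves $\mu$.

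\begin{lemma}\label{L:step}
For strictly positive $f\in\cD$, we have $\Ent f-\Ent P_1f\le C\cE(\sqrt f)$.
\end{lemma}

\begin{proof}
Let $X_0\sim\mu$. The left side is the expected entropy of $f(X_1)$ given $X_0$. The variables $\xi_x=\xi_{\{x\}}$ are independent, so by subadditivity of entropy it is at most $\sum_x\E\Ent_{\xi_x}f(X_1)$. Here $\Ent_{\xi_x}$ is the entropy over $\xi_x$ with everything else fixed. Recall that the entropy of a positive variable $F$ equals $\min_{b>0}\E\phi(F,b)$.

Let $J\ge r$ be the least radius such that $B_J(x)$ contains all $z$ with $y\leadsto z$ for some $y\in B_r(x)$, where arrivals at $x$ are not used. By Lemma \ref{L:chain}, $\P(J=j)\le Ce^{-j}$, and $b=(E_{B_J(x)}f)(X_1)$ does not depend on $\xi_x$. Moreover $J$ is a function of $\cR$, and $X_1$ has law $\mu$ given $\cR$. Thus
\[
\E\Ent_{\xi_x}f(X_1)\le C\sum_{j\ge r}e^{-j}\mu\big(\phi(f,E_{B_j(x)}f)\big).
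\]
Sum over $x$, and apply \eqref{ent} and \eqref{sumblocks}.
\end{proof}

\begin{lemma}\label{L:decay}
For strictly positive $f\in\cD$ and $t\ge1$, we have $\cE(\sqrt{P_tf})\le Ce^{-ct}\cE(\sqrt f)$.
\end{lemma}

\begin{proof}
Fix $x$, and write $E^j=E_{B_j(x)}$ and $\ell=\lceil2vt\rceil$. Define the kernels
\[
\cA=(1-E_x)P_t,\qquad\bar\cA=(1+E_x)P_t,
\]
and define $\cA^\cR,\bar\cA^\cR$ in the same way from $P^\cR_t$. Let $J$ be the least integer $j\ge\ell$ such that $\{z:x\leadsto z\}\subset B_j(x)$. Then $\cA^\cR E^J=0$, and $\P(J\ge j)\le e^{vt-j}$ for $j>\ell$. Consequently
\begin{equation}\label{AE}
\cA E^\ell=\E\big[\mathbf 1_{J>\ell}\,\cA^\cR(E^\ell-E^J)\big],
\end{equation}
and this operator has norm at most $4e^{-vt}$ on $L^1$. By reversibility and \eqref{F},
\[
\|\cA(1-E^\ell)\|_{1\to1}\le2\|(1-E^\ell)P_t\|_{\infty\to\infty}\le Ce^{-ct}.
\]
So $\|\cA\|_{1\to1}\le Ce^{-ct}$. The total variation kernel $|\cA|\le\bar\cA$ has the same norm on $L^1$, since both norms equal the essential supremum of the total variation of the adjoint kernel.

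By \eqref{AE},
\[
|\cA f|\le|\cA|\,|f-E^\ell f|+\E\Big[\mathbf 1_{J>\ell}\,\bar\cA^\cR\big(|f-E^\ell f|+|f-E^Jf|\big)\Big].
\]
Put $u_j=(\sqrt f-\sqrt{E^jf})^2$, so that $|f-E^jf|\le2\sqrt{fu_j}+u_j$, and put
\[
\Gamma=|\cA|u_\ell+\E\big[\mathbf 1_{J>\ell}\,\bar\cA^\cR(u_\ell+u_J)\big].
\]
The Cauchy--Schwarz inequality gives $|\cA f|\le2(3\Gamma\,\bar\cA f)^{1/2}+\Gamma$. Since also $|\cA f|\le\bar\cA f$, it follows that
\[
\big(\sqrt{P_tf}-\sqrt{E_xP_tf}\big)^2\le\frac{(\cA f)^2}{\bar\cA f}\le48\,\Gamma .
\]
Integrating and using \eqref{hell}, we obtain
\[
\big\|(1-E_x)\sqrt{P_tf}\big\|_2^2\le Ce^{-ct}\mu(u_\ell)+C\sum_{j>\ell}e^{vt-j}\mu(u_j).
\]
Summing over $x$ with \eqref{sumblocks} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:LSI}}

(a)$\Rightarrow$(b). Let $g$ be a cylinder function, and let $f=g^2+\alpha$ with $\alpha>0$. By \eqref{M}, $\Ent P_jf\to0$ as $j\to\infty$. Lemmas \ref{L:step} and \ref{L:decay} give
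\[
\Ent f=\sum_{j\ge0}\big(\Ent P_jf-\Ent P_{j+1}f\big)\le C\sum_{j\ge0}\cE(\sqrt{P_jf})\le C\cE(\sqrt f)\le C\cE(g).
\]
Now let $\alpha\to0$.

(b)$\Rightarrow$(c). This is the classical hypercontractivity argument \cite{G,SZ}. We check that it needs only stationarity. The inequality (b) extends to $\cD$ by approximation. Let $L$ be a dynamics as in (c), with semigroup $P_t$. For $g\in\cD$, stationarity and noise give
\[
-\mu(gLg)=\tfrac12\mu\big(L(g^2)-2gLg\big)\ge c\sum_x\int\big(g(\sigma^{\{x\}})-g(\sigma)\big)^2\mu(d\sigma)\ge c\,\cE(g).
\]
For $g>0$ and $q\ge2$, convexity gives $L(g^{q/2})\ge\frac q2g^{q/2-1}Lg$. Hence
\[
-\mu(g^{q-1}Lg)\ge-\tfrac2q\,\mu\big(g^{q/2}L(g^{q/2})\big)\ge\tfrac cq\Ent(g^q).
\]
Differentiating in $t$, we see that $\|P_tg\|_{q(t)}$ is nonincreasing for $q(t)=2e^{ct}$. Since (b) implies a Poincar\'e inequality, $P_t$ also contracts functions of mean zero exponentially in $L^2$. Together these facts give, for some $c>0$,
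\[
\|P_{2t}g-\mu(g)\|_q\le e^{-ct}\osc g,\qquad q=2e^{ct}.
\]

Let $g$ depend only on $B_n$, with $\osc g\le1$, and put $N=n+4vt$. Each cylinder set that fixes the spins in $B_N$ has measure at least $e^{-CN^d}$. On such a set, $P_{2t}g$ varies by at most $|B_n|e^{-2vt}$, by Lemma \ref{L:chain}. Therefore
\[
\theta(n,2t)\le|B_n|e^{-2vt}+e^{CN^d/q}e^{-ct}.
\]
If $N^d\le q$, this proves \eqref{M}. Otherwise $\theta(n,2t)\le1\le N^d/q$, which also proves it.

(c)$\Rightarrow$(a). Apply (c) to the heat-bath dynamics.\qed

\end{document}
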